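\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}

\newcommand{\E}[1]{\mathbf{E}\left\{#1\right\}}
\newcommand{\R}{\mathbb R}
\newcommand{\bw}{\operatorname{bw}}
\newcommand{\ld}{\operatorname{ld}}
\newcommand{\diam}{\operatorname{diam}}

\title[Heavy subtrees and the bandwidth of trees]{Heavy subtrees and the bandwidth of trees with an application to chordal graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{bandwidth, local density, heavy path, branching processes, approximation algorithms, chordal graphs}

\begin{document}

\begin{abstract}
We study the gap between the bandwidth of a tree and its local density, which is the standard lower bound. We show that a tree with $n$ vertices and local density $D$ has bandwidth $O(D\log n)$. The logarithm cannot be improved, and the best earlier bound was $O(D\log^{5/2}n)$. The proof keeps heavy subtrees together, discards thin layers at their boundaries, and controls the discarded parts by a subcritical branching argument. As a consequence, the bandwidth of trees and of chordal graphs can be approximated within a factor $O(\log n)$.
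\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected graph with $n\geq 2$ vertices. Its \emph{bandwidth} is
$$\bw(G)=\min_{\pi}\max_{uv\in E(G)}|\pi(u)-\pi(v)|,$$
where $\pi$ ranges over the bijections from $V(G)$ to $\{1,\ldots,n\}$. In an optimal ordering, the ball $B(v,r)$ of radius $r$ around $v$ lies within $r\bw(G)$ positions of $v$. Hence $\bw(G)\geq \ld(G)$, where
$$\ld(G)=\max_{v\in V(G),\ r\geq 1}\frac{|B(v,r)|-1}{2r}$$
is the \emph{local density}. We determine how large the ratio $\bw/\ld$ can be for a tree.

\subsection{Bandwidth and local density}
Computing the bandwidth is NP-hard for trees of maximum degree three \cite{GGJK}, and so is approximating the bandwidth of trees within any constant factor \cite{DFU}. Much of the work on approximation therefore compares it with the local density. The results go in two directions.

\begin{itemize}
\item[(i)] The ratio is unbounded. There are trees with bounded local density and bandwidth $\Omega(\log n)$; see Chv\'atalov\'a \cite{Chv} and Chung and Seymour \cite{CS}. An example is recalled in the appendix.
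\item[(ii)] The ratio is at most polylogarithmic. This was proved for all graphs by Feige \cite{Fei}, using volume respecting embeddings. For trees and chordal graphs, Gupta \cite{Gup} obtained $O(\log^{5/2}n)$ by cutting a tree into paths and stretching each path at a random rate. For trees that consist of a spine with paths attached, Haralambides, Makedon and Monien \cite{HMM} obtained $O(\log n)$, and Feige and Talwar \cite{FT} obtained the sharp bound $O(\log n/\log\log n)$.
\end{itemize}

The question whether $\log n$ is the true order of the gap goes back to Feige's work. As far as we know, it has remained open even for trees, and Gupta's bound has not been improved.

\subsection{Heavy subtrees and main results}
We settle the question for trees.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that every tree $T$ with $n\geq2$ vertices satisfies
$$\bw(T)\leq C\ld(T)\log(1+\diam T)\leq C\ld(T)\log n.$$
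A randomized algorithm finds such an ordering with probability at least $1/2$, using polynomially many arithmetic operations and uniform random numbers.
\end{thm}

By (i), both bounds are sharp up to the value of $C$. We do not settle the question for general graphs.

The plan of the proof loosely resembles that of Devroye, Holmgren and Sulzbach \cite{DHS}. They find a large binary subtree of a conditional Galton-Watson tree by ranking subtrees by size, keeping the heavy ones, and adding up the discarded parts over all scales. Their estimates depend on the Galton-Watson law and are not used here. For an arbitrary tree, the density condition and a random layout take their place.

We map the tree to the real line. At each of $O(\log n)$ scales, the line is divided into windows, and each window holds a part of the tree. By walking down heavy paths, we split this part at boundedly many places and hand the pieces to smaller windows. The pieces move as a whole. Only a thin layer at the boundary of each piece is discarded, and it is stretched along the line to bridge the distance moved. A point is then covered by layers of density $O(\ld(T))$ per scale, on average.

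The difficulty is that many branches of a layer may be dense at the same depth. We compress these depths and return them to the windows at a finer scale. There they produce new layers, which may again have dense parts. The stretching is random, so a fixed point is unlikely to meet a compressed part, and the resulting branching process is subcritical.

Several ingredients are borrowed. Heavy paths go back to Sleator and Tarjan \cite{ST}, and random stretching to Gupta \cite{Gup}. Nested windows whose densities increase slowly appear in the sparse tables of Itai, Konheim and Rodeh \cite{IKR}. The dense depths are selected by a maximal function, as in the Calder\'on-Zygmund decomposition.

We prove a weighted statement. Let $T$ be rooted, let $d(v)$ be the depth of $v$, and let each edge $e$ have a \emph{mass} $m(e)\geq0$. For a vertex $v$ with at least one child and an integer $b>d(v)$, the \emph{cell} $Q=(v,b)$ consists of the edges of the subtree rooted at $v$ that lie between depths $d(v)$ and $b$. Its \emph{height} is $t(Q)=b-d(v)$ and its total mass is $m(Q)$. It has two \emph{ends}: the \emph{top} $v$, and the \emph{bottom}, which is the possibly empty set of descendants of $v$ at depth $b$. We assume that, for some $D>0$,
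\begin{equation}\label{eq:D}
m(Q)\leq D\,t(Q)\qquad\text{for every cell }Q.
\end{equation}

\begin{thm}\label{thm:weighted}
There is an absolute constant $C$ with the following property. If $T$ has height $H\geq1$ and satisfies \eqref{eq:D}, then there is a map $f:V(T)\to\R$ such that
\begin{itemize}
\item[(i)] $|f(u)-f(v)|\leq C$ for every edge $uv$, and
\item[(ii)] for every interval of length one, the edges whose lower endpoint is mapped into it have total mass at most $CD\log(1+H)$.
\end{itemize}
The construction of Section \ref{sec:windows} yields such a map with probability at least $1/2$.
\end{thm}

Theorem \ref{thm:main} follows at once. With unit masses, \eqref{eq:D} holds for $D=2\ld(T)\geq 1$. List the vertices by increasing value of $f$. By (i) and (ii), there are $O(D\log(1+H))$ vertices between the endpoints of any edge.

\subsection{Chordal graphs}
Fix a vertex $s$ of $G$. Two vertices at distance $i$ from $s$ belong to the same \emph{cluster} if they are joined by a path that stays at distance at least $i$ from $s$. The clusters form a tree rooted at $\{s\}$, and every edge of $G$ lies in a cluster or joins a cluster to its parent. Let $\delta$ be the largest distance in $G$ between two vertices of the same cluster. Brandst\"adt, Chepoi and Dragan \cite{BCD} showed that $\delta\leq3$ if $G$ is chordal. More generally, $\delta$ is at most three times the tree-length of $G$ \cite{DG}.

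\begin{cor}
We have $\bw(G)=O((1+\delta)\ld(G)\log n)$. In particular, chordal graphs satisfy $\bw(G)=O(\ld(G)\log n)$, and their bandwidth has a randomized $O(\log n)$-approximation algorithm.
\end{cor}

\begin{proof}
Give each edge of the cluster tree the size of its lower cluster as mass. A vertex in a cluster at most $r$ levels below a cluster $X$ is within distance $r$ of $X$. It is therefore within distance $r+\delta$ of a fixed vertex of $X$. Thus \eqref{eq:D} holds with $D=2(1+\delta)\ld(G)$. Apply Theorem \ref{thm:weighted} and list the vertices of $G$ by the value of $f$ at their clusters.
\end{proof}

\subsection{Notation}
For a set $F$ of edges, $\mu_F$ is the measure on $\R$ that spreads the mass of each edge of $F$ uniformly between the depths of its endpoints. For such a measure $\mu$, we write $\|\mu\|$ for its total mass, and for an integer $c$ we set
$$\mu^*(c)=\sup_{r>0}\frac{\max(\mu[c-r,c],\,\mu[c,c+r])}{r}.$$
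The density of $\mu$ is constant between consecutive integers, so the supremum may be restricted to integer $r$. In particular, \eqref{eq:D} gives $\mu_Q^*(d(v))\leq D$ for $Q=(v,b)$. We write $|I|$ for the Lebesgue measure of $I\subseteq\R$. Throughout,
$$\Theta=320D,\qquad \beta=120,\qquad \kappa=12\beta^2.$$
The constant $\varepsilon\in(0,1/\kappa]$ is fixed in Section \ref{sec:congestion}. The constants $C_1,C_2,\ldots$ are absolute and do not depend on $\varepsilon$.

\section{Preliminary results and heavy paths}

We begin with a discrete form of the Hardy-Littlewood inequality.

\begin{lem}\label{lem:max}
Let $\mu=\mu_F\neq0$ and $\theta>0$. Fewer than $2\|\mu\|/\theta$ integers $c$ satisfy $\mu^*(c)>\theta$. Hence, for any $\mu=\mu_F$ and $k>0$, every set of at least $k$ integers contains one with $\mu^*(c)\leq 2\|\mu\|/k$.
\end{lem}

\begin{proof}
Consider the integers $c$ for which $\mu[c,c+r]>\theta r$ for some integer $r\geq1$. Take the smallest, discard $c,\ldots,c+r-1$, and repeat. The selected intervals have disjoint interiors, so there are fewer than $\|\mu\|/\theta$ such integers. Intervals $[c-r,c]$ are treated in the same way.
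\end{proof}

The next lemma divides a forest almost evenly with respect to two weights. The number of cuts does not depend on the size of the forest.

\begin{lem}\label{lem:heavy}
Let the edges of a rooted forest carry two non-negative weights. For $i=1,2$, let the $i$-th weight have total $V_i$ and be at most $\eta_i$ on each edge. For every integer $N\geq1$, there are a set $X$ of at most $4N$ vertices and a partition of the edges into $N$ possibly empty classes such that
\begin{itemize}
\item[(i)] edges that share a vertex outside $X$ are in the same class, and
\item[(ii)] the $i$-th weight of each class differs from $V_i/N$ by at most $V_i/(2N)+\eta_i$.
\end{itemize}
\end{lem}

\begin{proof}
Fix $i$, and let the size of a vertex be the $i$-th weight of the edges below it. Suppose that some root has size greater than $V_i/(2N)$. Follow its heavy path, always moving to a child of largest size, and stop at the last vertex of size greater than $V_i/(2N)$. Put this vertex in $X$ and remove the edges below it. Each removed branch has weight at most $V_i/(2N)+\eta_i$. Update the sizes and repeat. This ends after fewer than $2N$ steps.

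Do this for both weights, starting each time from the whole forest. Splitting the forest at $X$ divides the edges into pieces whose $i$-th weight is at most $V_i/(2N)+\eta_i$ for both $i$.

Sort the pieces by decreasing first weight, and deal them to the classes in rounds of $N$, adding empty pieces if necessary. In each round every class receives one piece. Within a round, pieces of larger second weight go to classes whose current second weight is smaller.

The first weights of two classes differ by at most the sum over the rounds of the largest minus the smallest first weight in the round. This sum is at most the largest first weight of a piece. For the second weight, the current difference between two classes and its increment in a round have opposite signs. So this difference never exceeds the largest second weight of a piece. This proves (ii).
\end{proof}

We also need to divide a cell $Q=(v,b)$ into shorter ones. Let $\lambda\leq t(Q)$ be a positive integer. The \emph{subdivision of $Q$ at scale $\lambda$} is defined recursively. If $t(Q)\leq3\lambda$, keep $Q$. Otherwise, let $\mu$ be the restriction of $\mu_Q$ to $[d(v),d(v)+5\lambda]$. By Lemma \ref{lem:max}, there is an integer $c\in[d(v)+\lambda,d(v)+2\lambda)$ with
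\begin{equation}\label{eq:cut}
\mu^*(c)\leq \frac{2\|\mu\|}{\lambda}\leq10D.
\end{equation}
Keep $(v,c)$, and subdivide each cell $(u,b)$ with $u$ in the bottom of $(v,c)$.

All resulting subcells have heights in $[\lambda,3\lambda]$. We call the subcell at the top of $Q$ \emph{first}, and those that end at depth $b$ \emph{last}. The measure $\mu$ in \eqref{eq:cut} includes the mass of $(v,c)$ and of all subcells directly below it.

\section{Stretching a cell: local estimates}

Call a cell \emph{regular} if $\mu_Q^*\leq10D$ at the depths $a<b$ of both its ends. For a regular cell $Q$, an integer $c\in[a,b]$ is \emph{good} if $\mu_Q^*(c)\leq\Theta$, and \emph{bad} otherwise. Both $a$ and $b$ are good. The intervals between consecutive good integers are the \emph{gaps}. A gap is \emph{short} if it has length one, and \emph{long} otherwise. A gap of length $k$ has mass at most $\Theta k$.

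Given an increasing homeomorphism $\chi$ of $[a,b]$, define the \emph{cost} of $y\in(a,b)$ by
$$Z_Q(y)=\begin{cases}
1&\text{if $\chi(y)$ is interior to a long gap},\\
\varepsilon\mu_Q(A)/\Theta&\text{if $\chi(y)$ is interior to a short gap $A$},\\
0&\text{otherwise}.
\end{cases}$$
Set $Z_Q=0$ outside $(a,b)$. Then $0\leq Z_Q\leq1$.

\begin{lem}\label{lem:regular}
For every regular cell $Q$, there is a random $\chi$ with the following properties.
\begin{itemize}
\item[(i)] The preimage of a short gap has length in $[3/4,3]$. The preimage of a long gap of length $k$ has length in $[3\varepsilon k/4,3\varepsilon k]$.
\item[(ii)] Let $y\in(a,b)$, let $c\in\{a,b\}$ be nearest to $y$, and let $r=|y-c|$. Then
$$\E{Z_Q(y)}\leq\frac{15\varepsilon}{\Theta}\cdot\frac{\mu_Q[c-12r,c+12r]}{r}.$$
\end{itemize}
\end{lem}

\begin{proof}
Write $\mu=\mu_Q$ and $t=b-a$. Let $L$ be the union of the long gaps. We claim that
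\begin{equation}\label{eq:long}
|L\cap[a,a+r]|\leq\frac{4\mu[a,a+4r]}{\Theta}\leq\frac r2,\qquad r>0.
\end{equation}
First let $r$ be an integer, and let $c'\leq a+r$ be bad. If $\mu[c',c'+k]>\Theta k$, then $\Theta k<10D(r+k)$ by regularity, so $k<r$. Hence $c'$ is also bad for the restriction of $\mu$ to $[a,a+2r]$. Every interval between consecutive integers in $L$ has a bad endpoint. By Lemma \ref{lem:max},
$$|L\cap[a,a+r]|\leq4\mu[a,a+2r]/\Theta\leq r/4.$$
For $r=1$, the left side is an integer and therefore vanishes. This proves \eqref{eq:long} for $r\leq1$. For real $r>1$, use $\lceil r\rceil\leq2r$. The symmetric statement holds at $b$.

For $z\in[a,b]$, set
$$\psi(z)=|[a,z]\setminus L|+\varepsilon|[a,z]\cap L|,\qquad \tau=\psi(b).$$
By \eqref{eq:long}, $(z-a)/2\leq\psi(z)\leq z-a$. Let $U$ be uniform on $[1/3,2/3]$. Let $\phi$ be linear on both halves of $[a,b]$, with values $0$, $\tau U$ and $\tau$ at $a$, $(a+b)/2$ and $b$. Define $\chi=\psi^{-1}\circ\phi$. Both slopes of $\phi$ lie in $[1/3,4/3]$, which gives (i).

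For (ii), we may assume by symmetry that $c=a$. Then $\phi(y)=2Ur\tau/t$ is uniform on a subinterval of $[0,4r/3]$ of length at least $r/3$. Thus $\chi(y)\in[a,a+3r]$, and its density is at most $3\varepsilon/r$ on $L$ and at most $3/r$ elsewhere. Therefore,
$$\E{Z_Q(y)}\leq\frac{3\varepsilon}{r}\left(|L\cap[a,a+3r]|+\frac{\mu[a,a+3r]}{\Theta}\right),$$
and \eqref{eq:long} concludes the proof.
\end{proof}

An arbitrary cell $Q=(v,b)$ is split into regular cells, called its \emph{units}, by the following recursion. Start with $P=Q$. If $P=(u,b)$ has height one, it is a unit. Otherwise, the closed middle third of $[d(u),b]$ contains at least $t(P)/5$ integers. By Lemma \ref{lem:max}, one of them, $c(P)$, satisfies
\begin{equation}\label{eq:unit}
\mu_P^*(c(P))\leq10\,m(P)/t(P)\leq10D.
\end{equation}
Make $(u,c(P))$ the unit of $P$, and continue with each cell $(u',b)$ whose top is in the bottom of this unit. We call the cells $P$ met in this recursion \emph{tails}. If one tail is properly contained in another, the ratio of their heights is at most $2/3$.

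Apply Lemma \ref{lem:regular} independently to all units of $Q$, and let $S_Q(y)$ be the sum of their costs at $y$.

\begin{prop}\label{prop:ramp}
Let the ends of $Q$ have depths $a<b$. For $y\in(a,b)$, put $r=y-a$ and $s=b-y$. Then $S_Q(y)$ is a sum of independent random variables with values in $[0,1]$, and
$$\E{S_Q(y)}\leq\frac{40\varepsilon}{D}\left(\frac{\mu_Q[a,a+12r]}{r}+\frac{\mu_Q[b-12s,b]}{s}\right).$$
\end{prop}

\begin{proof}
Only units with $y$ strictly between the depths of their ends contribute. We add up the last fraction in Lemma \ref{lem:regular} (ii) over these units, in three groups.

First, consider the units whose bottom is nearest to $y$. Their tails $P$ are edge-disjoint, since a tail properly contained in $P$ starts at a depth greater than $y$. If $t(P)\geq2$, then $s<t(P)\leq3s$, and by \eqref{eq:unit} the fraction is at most $120\,m(P)/s$. If $t(P)=1$, it is at most $12\,m(P)=12\mu_P[b-s,b]/s$. This group contributes at most $120\mu_Q[b-3s,b]/s$.

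Second, if the unit at the top of $Q$ has its top nearest to $y$, it contributes at most $\mu_Q[a,a+12r]/r$.

Each remaining unit has its top nearest to $y$, and this top lies in the bottom of the unit of some tail $P$. All units that belong to the same $P$ have the same distance $r'=y-c(P)$. Together they contribute at most
$$\frac{\mu_P[c(P),c(P)+12r']}{r'}\leq\frac{120\,m(P)}{t(P)}.$$
Here $t(P)>s\geq(b-c(P))/2\geq t(P)/6$. Since $(3/2)^5>6$, each edge lies in at most five such tails. This group contributes at most $600\mu_Q[b-6s,b]/s$.

The claim follows because $15\cdot720/320<40$.
\end{proof}

We use this as follows. Suppose that the top and the bottom of $Q$ have been given positions $p\neq q$ on the line. Let $\ell$ be the affine map with $\ell(a)=p$ and $\ell(b)=q$. To \emph{stretch} $Q$, place every vertex at a good depth $c$ of a unit at $\ell(\chi^{-1}(c))$, where $\chi$ belongs to that unit. This is consistent where units meet, since $\chi$ fixes both end depths. The \emph{speed} of $Q$ is $|p-q|/t(Q)$. Its \emph{cost at} $x\in\R$ is $S_Q(\ell^{-1}(x))$, which vanishes unless $x$ lies strictly between $p$ and $q$.

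The \emph{span} of a gap $A$ is the interval $\ell(\chi^{-1}(A))$. The edges of a unit in a short gap have both endpoints placed. We call them \emph{finished}, and we call the span their \emph{trace}. The edges of a unit in a long gap form a \emph{bundle}. The vertices at the two extreme depths of a bundle are placed at the endpoints of its span, and its other vertices are not yet placed.

All speeds will lie in $[1/3,\kappa]$. By Lemma \ref{lem:regular} (i), these traces then have lengths in $[1/4,3\kappa]$. A bundle $F$ with a gap of length $k\geq2$ and span $K$ satisfies
\begin{equation}\label{eq:bundle}
\varepsilon k/4\leq|K|\leq3\kappa\varepsilon k\leq3k,\qquad m(F)\leq\Theta k\leq4\Theta|K|/\varepsilon.
\end{equation}

\section{The windows}\label{sec:windows}

Let $J=\max(1,\lceil\log_\beta H\rceil)$, and let $\lambda_j=\beta^{J-j}$ for $0\leq j\leq J$. All vertices will be placed in $I_0=[0,\lambda_0]$.

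\subsection{The state at level $j$}
The interval $I_0$ is divided into closed intervals with disjoint interiors and lengths in $[\lambda_j,6\lambda_j]$, called \emph{windows}. Each window \emph{holds} a family of cells with heights in $[\lambda_j,3\lambda_j]$. Every edge of $T$ is finished, or belongs to a bundle waiting for a later level, or belongs to exactly one held cell. The vertices of a held cell outside its ends are not yet placed.

The ends of the cells held by a window $I$ are partitioned into \emph{gates}. All ends in a gate have the same depth. There are two kinds of gates.
\begin{itemize}
\item An \emph{open} gate consists of the bottom of one cell together with the tops that lie in this bottom. Its vertices are not yet placed, and all edges at these vertices belong to the cells of the gate.
\item A \emph{closed} gate has a position, at which all its vertices are placed. This position is an endpoint of $I$, or an endpoint of the span of a bundle that has entered $I$ in Step 4 below.
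\end{itemize}
The \emph{weight} of a gate $g$ at depth $c$ is $w(g)=\mu_F^*(c)$, where $F$ is the union of the cells with an end in $g$. We maintain that
\begin{equation}\label{eq:gate}
w(g)\leq\Theta\qquad\text{for every gate }g.
\end{equation}
Let $M(I)$ be the total mass held by $I$, and let $W(I)$ be the total weight of its closed gates.

At level $0$, the only window is $I_0$. It holds the cell of height $2\lambda_0$ whose top is the root. The top is a closed gate at position $0$, and the empty bottom is an open gate. Since $H\leq\lambda_0$, we have $M(I_0)\leq D\lambda_0$, and both gates have weight at most $D$.

\subsection{From level $j$ to level $j+1$}
Let $j<J$ and $\lambda=\lambda_{j+1}$. We perform Steps 1--3 in each window $I$, and then Step 4.

\medskip\noindent\textbf{Step 1: splitting.}
Let $N=\lfloor|I|/(2\lambda)\rfloor$, so that $60\leq N\leq360$. For a held cell $Q$, set
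$$\omega(Q)=\frac2\lambda\sum_c\mu_Q[c-5\lambda,c+5\lambda],$$
where $c$ ranges over the depths of those ends of $Q$ that lie in closed gates. Then $\omega(Q)\leq20\Theta$ and $\sum_Q\omega(Q)\leq20W(I)$.

Form a graph whose edges are the held cells. It has one vertex for each open gate and a separate vertex for each end in a closed gate. Each vertex has at most one cell above it, so this graph is a rooted forest. Apply Lemma \ref{lem:heavy} with the weights $m$ and $\omega$, and with $\eta_1=3D\lambda_j$ and $\eta_2=20\Theta$. Close each open gate in $X$, at the left endpoint of $I$.

Let $M_1,\ldots,M_N$ be the masses of the classes. Divide $I$ into windows $I_1',\ldots,I_N'$ with
\begin{equation}\label{eq:length}
|I_i'|=|I|\cdot\frac{M_i+2\eta_1}{M(I)+2N\eta_1},
\end{equation}
and give the $i$-th class to $I_i'$. By Lemma \ref{lem:heavy} (ii), $|I_i'|$ lies between $|I|/(2N)$ and $3|I|/(2N)$, and hence in $[\lambda,6\lambda]$. Let $q_i$ be an endpoint of $I_i'$ that lies in the interior of $I$.

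\medskip\noindent\textbf{Step 2: subdividing.}
Subdivide each cell at scale $\lambda$. Each cut \eqref{eq:cut} creates an open gate of weight at most $10D$, which we call \emph{fresh}. Each old open gate splits into open gates, one for each last subcell above it, and these have no larger weight. By Lemma \ref{lem:heavy} (i), the cells of any open gate belong to the same new window. Since $\lambda_j>3\lambda$, no subcell is both first and last.

\medskip\noindent\textbf{Step 3: stretching.}
Call a subcell a \emph{ramp} if one of its ends lies in a gate that was closed at the end of Step 1. Its other end lies in a fresh gate. If the ramp was given to $I_i'$, close this fresh gate at position $q_i$. Then remove all ramps from the windows and stretch them, using new independent random variables.

We check the speeds. We show in Step 4 that a bundle entering $I$ has a span that contains $I$ and has length at most $12\beta\lambda_j$. Hence the position $p$ of a closed gate of $I$ is not interior to $I$, and
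$$\lambda\leq|p-q_i|\leq12\beta\lambda_j=\kappa\lambda.$$
A ramp has height in $[\lambda,3\lambda]$, so its speed is in $[1/3,\kappa]$.

\medskip\noindent\textbf{Step 4: bundles.}
Consider a new bundle with span $K$ and a gap of length $k$. If $|K|<12$, place its remaining vertices at an endpoint of $K$, and declare its edges finished with trace $K$.

Otherwise, the bundle waits for the smallest level $i$ with $12\lambda_i\leq|K|$. By \eqref{eq:bundle}, $4\lambda_i\leq k\leq3\lambda_{j+1}$, so $i>j+1$. By minimality, $|K|<12\beta\lambda_i$.

Once the windows of level $i$ have been formed, the bundle \emph{enters} one that contains the midpoint of $K$. This window is contained in $K$. The bundle is a union of cells of height $k\geq\lambda_i$, which we subdivide at scale $\lambda_i$. The cuts give open gates of weight at most $10D$. The ends at each of the two extreme depths form one closed gate. These two gates have weight at most $\Theta$, because their depths were good. Thus \eqref{eq:gate} is preserved.

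\subsection{The last level}
At level $J$, no bundle is waiting. In each window $I$, place all remaining vertices of the held cells at the left endpoint of $I$. Declare the edges of these cells finished with trace $I$.

This defines the map $f$, and each edge $e$ has a trace $R_e\subseteq I_0$. In all three ways of finishing an edge,
\begin{equation}\label{eq:trace}
\varepsilon/2\leq|R_e|\leq3\kappa,\quad\text{and both endpoints of $e$ are within distance $12\beta$ of $R_e$}.
\end{equation}
This proves part (i) of Theorem \ref{thm:weighted}. If $T$ has $n$ vertices, there are $O(\log n)$ levels, each with $O(n)$ cells and windows. So the construction takes polynomially many operations.

\section{Congestion}\label{sec:congestion}

It remains to bound
$$\rho(x)=\sum_{e:\,x\in R_e}m(e),\qquad x\in I_0.$$
Let $S_j(x)$ be the total cost at $x$ of the ramps stretched between levels $j$ and $j+1$. Let $A_j(x)$ be its conditional expectation given the construction up to level $j$, which determines these ramps and their units. Put
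$$S(x)=\sum_{j<J}S_j(x),\qquad A(x)=\sum_{j<J}A_j(x).$$

The next two results hold for every outcome of the construction. In both, we exclude the finitely many $x$ that are endpoints of windows or spans. Let $I_j$ be the window of level $j$ that contains $x$, and let $Y_j$ be the number of bundles that enter it. Let $Y$ be the number of all bundles whose span contains $x$. Each of these contributes $1$ to the cost at $x$. Since a bundle enters a window inside its span,
\begin{equation}\label{eq:Y}
\sum_{j=1}^JY_j\leq Y\leq S(x).
\end{equation}

\begin{lem}\label{lem:window}
We have
$$\sum_{j=0}^JW(I_j)\leq C_1D\,(J+S(x)),\qquad \frac{M(I_J)}{|I_J|}\leq\frac{C_1D}{\varepsilon}\,(J+S(x)).$$
\end{lem}

\begin{proof}
Consider the passage from level $j$ to level $j+1$, with $\lambda=\lambda_{j+1}$. Let $Q$ be a held cell with ends at depths $a<b$.

If the top of $Q$ is closed after Step 1, then Step 3 closes the fresh gate below its first subcell. By \eqref{eq:cut}, this gate has weight at most $2\mu_Q[a,a+5\lambda]/\lambda$.

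If the bottom is closed, then Step 3 closes the fresh gates above the last subcells. These gates come from cuts of cells $(u,b)$ with $d(u)\geq b-5\lambda$. Such cells are edge-disjoint, since the subdivision stops after the cut. By \eqref{eq:cut}, the gates have total weight at most $2\mu_Q[b-5\lambda,b]/\lambda$.

These bounds hold before the ramps are removed. Summing over the ends in a gate $g$ that is closed after Step 1, we see that
\begin{equation}\label{eq:twenty}
\text{the fresh gates closed because of $g$ have total weight at most $20\,w(g)$.}
\end{equation}
The same bounds show that, in a cell $Q$, the fresh gates closed because of gates that were already closed before Step 1 have total weight at most $\omega(Q)$. Step 1 closes at most $4N$ further gates. By Lemma \ref{lem:heavy} (ii), \eqref{eq:gate} and \eqref{eq:twenty},
\begin{align*}
W(I_{j+1})&\leq\frac{3}{2N}\cdot20\,W(I_j)+20\Theta+80N\Theta+2\Theta Y_{j+1}\\
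&\leq\frac12W(I_j)+C_2D\,(1+Y_{j+1}),
\end{align*}
where we used $60\leq N\leq360$. Summing over $j$ and using \eqref{eq:Y} gives the first claim.

By \eqref{eq:bundle}, a bundle that enters at level $j+1$ has mass at most $48\beta\Theta\lambda/\varepsilon$. Hence, by \eqref{eq:length},
$$\frac{M(I_{j+1})}{|I_{j+1}|}\leq\frac{M(I_j)}{|I_j|}+6ND+\frac{48\beta\Theta}{\varepsilon}\,Y_{j+1}.$$
The second claim follows by summation.
\end{proof}

The first inequality below says that each level and each bundle at $x$ give rise to an expected cost of order $\varepsilon$.

\begin{prop}\label{prop:branch}
We have
$$A(x)\leq C_3\,\varepsilon\,(J+S(x)),\qquad \rho(x)\leq\frac{C_3D}{\varepsilon}\,(J+S(x)).$$
\end{prop}

\begin{proof}
Say that a ramp \emph{covers} $x$ if $x$ lies strictly between the positions of its ends. Proposition \ref{prop:ramp} bounds the expected cost of such a ramp by $40\varepsilon/D$ times a sum of two fractions, one for each end.

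Let $g$ be a gate at depth $c$ and position $p$, either closed after Step 1 or closed in Step 3. Put $z=|x-p|$. For a covering ramp $Q$ with an end in $g$, the distance between $\ell^{-1}(x)$ and $c$ lies in $[z/\kappa,3z]$. So the fraction for this end is at most $\kappa\,\mu_Q[c-36z,c+36z]/z$. These fractions add up to at most $72\kappa\,w(g)$, where the weight is taken before the ramps are removed. Together with \eqref{eq:twenty}, this shows that the ramps at a gate $g$ closed after Step 1 have total expected cost at most
$$\frac{40\varepsilon}{D}\cdot72\kappa\cdot21\,w(g).$$

If such a gate is at an endpoint of its window, its ramps can cover $x$ only if this window contains $x$. Over all levels, these gates have total weight at most $\sum_{j<J}(W(I_j)+1440\,\Theta)$. Otherwise, the gate is one of the two closed gates of a bundle, and its ramps can cover $x$ only if the span of this bundle contains $x$. These gates have total weight at most $2\Theta Y$. The first inequality now follows from \eqref{eq:Y} and Lemma \ref{lem:window}.

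For the second, we distinguish the three ways of finishing an edge. Short gaps contribute at most $\Theta S(x)/\varepsilon$ to $\rho(x)$, by the definition of the cost. Bundles with spans shorter than $12$ contribute at most $48\Theta Y/\varepsilon$, by \eqref{eq:bundle}. The last level contributes $M(I_J)$, where $|I_J|\leq6$. We conclude with \eqref{eq:Y} and Lemma \ref{lem:window}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weighted}]
Fix $\varepsilon=\min(1/\kappa,1/(4C_3))$. Let $x\in I_0$ be arbitrary. Given the construction up to level $j$, the cost $S_j(x)$ is a sum of independent variables with values in $[0,1]$. Since $e^z\leq1+2z$ on $[0,1]$, the conditional expectation of $\exp(S_j(x))$ is at most $\exp(2A_j(x))$. Iterating over the levels gives
$$\E{\exp(S(x)-2A(x))}\leq1.$$
By Proposition \ref{prop:branch}, every outcome satisfies $S(x)-2A(x)\geq(S(x)-J)/2$ for all but finitely many $x$. By Fubini's theorem and Markov's inequality, with probability at least $1/2$,
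$$\int_{I_0}e^{S(x)/2}\,dx\leq2\lambda_0\,e^{J/2}.$$

Assume that this holds. Recall that $\lambda_0=\beta^J$. For every interval $I\subseteq I_0$ of length one, Jensen's inequality gives
$$\int_IS(x)\,dx\leq2\log\left(2\beta^Je^{J/2}\right)\leq C_4J.$$
By Proposition \ref{prop:branch}, $\int_I\rho(x)\,dx\leq C_5DJ/\varepsilon$.

Now let $I$ be any interval of length one, and let $I^+$ be the set of points of $I_0$ within distance $12\beta+3\kappa$ of $I$. By \eqref{eq:trace}, an edge with an endpoint placed in $I$ has a trace of length at least $\varepsilon/2$ inside $I^+$. The total mass of these edges is therefore at most
$$\frac2\varepsilon\int_{I^+}\rho(x)\,dx\leq\frac{C_6DJ}{\varepsilon^2}.$$
Since $\varepsilon$ is an absolute constant and $J=O(\log(1+H))$, this proves (ii).
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCD} A.~Brandst\"adt, V.~Chepoi and F.~Dragan. Distance approximating trees for chordal and dually chordal graphs. \emph{J. Algorithms}, 30:166--184, 1999.

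\bibitem{CS} F.~R.~K.~Chung and P.~D.~Seymour. Graphs with small bandwidth and cutwidth. \emph{Discrete Math.}, 75:113--119, 1989.

\bibitem{Chv} J.~Chv\'atalov\'a. \emph{On the bandwidth problem for graphs}. PhD thesis, University of Waterloo, 1980.

\bibitem{DHS} L.~Devroye, C.~Holmgren and H.~Sulzbach. The heavy path approach to Galton-Watson trees with an application to Apollonian networks. arXiv:1701.02527, 2017.

\bibitem{DG} Y.~Dourisboure and C.~Gavoille. Tree-decompositions with bags of small diameter. \emph{Discrete Math.}, 307:2008--2029, 2007.

\bibitem{DFU} C.~Dubey, U.~Feige and W.~Unger. Hardness results for approximating the bandwidth. \emph{J. Comput. System Sci.}, 77:62--90, 2011.

\bibitem{Fei} U.~Feige. Approximating the bandwidth via volume respecting embeddings. \emph{J. Comput. System Sci.}, 60:510--539, 2000.

\bibitem{FT} U.~Feige and K.~Talwar. Approximating the bandwidth of caterpillars. \emph{Algorithmica}, 55:190--204, 2009.

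\bibitem{GGJK} M.~R.~Garey, R.~L.~Graham, D.~S.~Johnson and D.~E.~Knuth. Complexity results for bandwidth minimization. \emph{SIAM J. Appl. Math.}, 34:477--495, 1978.

\bibitem{Gup} A.~Gupta. Improved bandwidth approximation for trees and chordal graphs. \emph{J. Algorithms}, 40:24--36, 2001.

\bibitem{HMM} J.~Haralambides, F.~Makedon and B.~Monien. Bandwidth minimization: an approximation algorithm for caterpillars. \emph{Math. Systems Theory}, 24:169--177, 1991.

\bibitem{IKR} A.~Itai, A.~G.~Konheim and M.~Rodeh. A sparse table implementation of priority queues. In \emph{Automata, Languages and Programming}, Lecture Notes in Comput. Sci. 115, pages 417--431. Springer, 1981.

\bibitem{ST} D.~D.~Sleator and R.~E.~Tarjan. A data structure for dynamic trees. \emph{J. Comput. System Sci.}, 26:362--391, 1983.

\end{thebibliography}

\section*{Appendix: the lower bound}

The lower bound in the introduction is known \cite{Chv,CS}. We include a standard example for completeness. Let $T_0$ be a single vertex. Obtain $T_{k+1}$ by joining a new root to the roots of three copies of $T_k$ by paths of length $4^k$. Then $T_k$ has height $H_k=(4^k-1)/3$ and at most $3\cdot4^k$ edges.

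We first bound the local density. Let the altitude of a vertex be its distance to the leaves below it. A vertex of altitude $h$ has a subtree with at most $9h+4$ vertices. The ball of radius $r$ around it lies in the subtree of an ancestor of altitude at most $h+r$. If $h\leq4r$, the ball thus has at most $45r+4$ vertices. If $h>4r$, then $[h-r,h+r]$ contains at most one of the numbers $H_i$, and the ball has at most three vertices at each altitude. Hence $\ld(T_k)\leq24$.

Now take an optimal ordering of $T_{k+1}$, and let $b=\bw(T_{k+1})$. The path from the first to the last vertex misses one copy of $T_k$, and it has a vertex among any $b$ consecutive positions. So every edge of that copy whose endpoints are $b$ positions apart has a vertex of the path strictly between them. Restricting the ordering to the copy gives $\bw(T_k)\leq b-1$. Therefore $\bw(T_k)\geq k=\Omega(\log|V(T_k)|)$.

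\end{document}
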